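\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\w}{\mathsf w}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Asymptotic stability for the radial INLS]{Asymptotic stability of ground states of the three-dimensional inhomogeneous NLS equation without spectral assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider radial solutions of
\[
iu_t+\Delta u+|x|^{-b}|u|^{p-1}u=0
\]
in $\R^3$, with $0\le b<2$. We prove that a bounded solution which stays near the ground state splits into a ground state, a free wave and a remainder that tends to zero in $\dot H^1$. This holds for all but countably many $p$ in the whole intercritical range and in an interval of mass-subcritical exponents. In that interval it gives radial asymptotic stability, also for the classical equation ($b=0$). Nothing is assumed about internal modes, resonances or the Fermi golden rule. We show that an oscillation of the ground state forces the solution to vanish somewhere in its exponentially small tail, and that this zero emits radiation.
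\end{abstract}

\maketitle

\section{Introduction}

We study the focusing inhomogeneous nonlinear Schr\"odinger equation
\begin{equation}\label{INLS}
iu_t+\Delta u+|x|^{-b}|u|^{p-1}u=0,\qquad u(0)=u_0\in H^1(\R^3),
\end{equation}
where $0\le b<2$ and $1<p<5-2b$. The value $b=0$ is allowed throughout.

The problem is locally well-posed, with uniqueness in $L^\infty_tH^1_x$ (Cazenave \cite{Caz}, Genoud and Stuart \cite{GS}). The flow conserves the mass and the energy
\[
E[u]=\frac12\int|\nabla u|^2-\frac1{p+1}\int|x|^{-b}|u|^{p+1}.
\]
The scaling symmetry preserves the $\dot H^{s_c}$ norm, where $s_c=\frac32-\frac{2-b}{p-1}$. The \emph{ground state} $Q$ is the positive radial $H^1$ solution of $\Delta Q-Q+|x|^{-b}Q^p=0$. It is unique and decreasing \cite{Kw,Ya}. Its rescalings $Q_\omega(x)=\omega^{\frac{2-b}{2(p-1)}}Q(\sqrt\omega x)$ give standing waves $e^{i\omega t}Q_\omega$. One has $E[Q_\omega]=\omega^{1-s_c}E[Q]$, and $E[Q]$ has the sign of $s_c$.

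For $0<s_c<1$, the ground state fixes the mass-energy threshold of the scattering theory. See Holmer and Roudenko \cite{HR}, Campos \cite{Ca} and Cardoso et al.\ \cite{CFGM} for scattering below it, Yang \cite{Yang} for recent progress on blow-up, and Campos and Murphy \cite{CM} for the threshold itself. To go above the threshold one must understand the solutions that stay near $Q$. They are expected to converge to a ground state, up to radiation. This is known for $b=0$, $p=3$ (Schlag \cite{Sch}, Beceanu \cite{Be}, Nakanishi and Schlag \cite{NS}). It depends on spectral properties of that particular linearized operator, verified with computer assistance \cite{CHS,LY}.

For $s_c<0$, the ground state is orbitally stable \cite{CL,dBF}, and the same question is the problem of \emph{asymptotic stability}. The theory of Soffer and Weinstein \cite{SW}, Sigal \cite{Si}, Buslaev and Perelman \cite{BP} and Cuccagna \cite{Cu} assumes that there are no embedded eigenvalues or threshold resonances. It also assumes that each internal mode satisfies a nondegeneracy condition, the Fermi golden rule; see the survey \cite{CuM}. For some one-dimensional equations near the integrable one, these hypotheses have been checked (Martel \cite{Ma}, Cuccagna and Maeda \cite{CuM2}). To our knowledge, asymptotic stability is not known for any pure power in dimension three. Just below $s_c=0$ there is an internal mode of small frequency \cite{CGNT}, so the golden rule would be needed at an order that tends to infinity as $s_c\to0$.

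We first state a rigidity result. A solution that is bounded in $H^1$ on all of $\R$ is called \emph{nonradiative} if $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to+\infty$ and as $t\to-\infty$.

\begin{theorem}[Liouville theorem]\label{liouville}
There are a countable set $\mathcal E$ and, for each $0\le b<2$, a number $s_0>0$ with the following property. Assume
\begin{equation}\label{H}
-s_0<s_c<1,\qquad s_c\ne0,\qquad p\notin\mathcal E .
\end{equation}
For every $A>0$ there is $\eta>0$ such that every radial nonradiative solution with
\[
\sup_{t\in\R}\|u(t)\|_{H^1}\le A,\qquad \sup_{t\in\R}\inf_{\theta}\|u(t)-e^{i\theta}Q\|_{L^4}\le\eta
\]
has the form $e^{i(\omega t+\theta_0)}Q_\omega$.
\end{theorem}

It leads to our main theorem, in which the radiation may be large.

\begin{theorem}\label{main}
Assume \eqref{H} and let $A,\eta$ be as above. Let $u$ be a radial solution of \eqref{INLS} on $[0,\infty)$ with
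\[
\sup_{t\ge0}\|u(t)\|_{H^1}\le A,\qquad\limsup_{t\to\infty}\inf_\theta\|u(t)-e^{i\theta}Q\|_{L^4}<\eta .
\]
Then there are $\omega_+>0$, $u_+\in H^1$ and a real function $\theta(t)$ such that
\begin{equation}\label{res}
\lim_{t\to\infty}\big\|u(t)-e^{i\theta(t)}Q_{\omega_+}-e^{it\Delta}u_+\big\|_{\dot H^1}=0 .
\end{equation}
\end{theorem}

Orbital stability \cite{CL,dBF} says that for $s_c<0$, radial data close to $Q$ in $H^1$ give global solutions that remain close to $\{e^{i\theta}Q\}$. We therefore obtain the following.

\begin{coro}[Asymptotic stability]
Assume \eqref{H} with $s_c<0$. Then \eqref{res} holds for all radial $u_0$ sufficiently close to $Q$ in $H^1$. In particular, this applies to $iu_t+\Delta u+|u|^{p-1}u=0$ in $\R^3$, for all but countably many $p$ in an interval $(p_0,7/3)$.
\end{coro}

\begin{re}
The set $\mathcal E$ consists of the rational numbers and of the zeros of the explicit analytic functions in Lemma \ref{cd}, shifted by one. In particular the cubic equation is not covered. We do not compute $s_0$. The remainder in \eqref{res} is bounded in $L^2$, but we do not prove that its mass tends to zero. The topology is the same as in Tao's theorem \cite{Tao}.
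\end{re}

\begin{re}
Here is the mechanism. We show that every oscillating mode of the linearized equation has a component that decays more slowly than $Q$. However small the mode is, this component overtakes $Q$ at some large radius. There the phase of $u$ slips, and $u$ has a zero in space-time. The function $|u|^{p-1}u$ is singular at the zero and emits waves of high frequency. Finally we show that these waves cannot be cancelled.

The reduction to a Liouville theorem follows Martel and Merle \cite{MM}. The use of incoming and outgoing waves comes from Tao \cite{Tao}. The time spectrum of nonradiative solutions was exploited by Komech and Komech \cite{KK} and Comech \cite{Co}. Lemma \ref{pos} uses the comparison functions of Kwong \cite{Kw}. Lemma \ref{linear} shoots from infinity, as in Perelman's one-dimensional argument (see \cite{KS}).
\end{re}

Section 2 collects the basic estimates and the linear theory. Theorem \ref{liouville} is proved in Section 3, and Theorem \ref{main} in Section 4.

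\section{Notation and basic estimates}

Put $\alpha=p-1$, $\beta=b+\alpha$ and $F(z)=|z|^\alpha z$. We take $s_0$ small, so that $\beta>1$. The function $v=ru$, extended as an odd function of $r$, solves
\begin{equation}\label{eq}
iv_t+v_{rr}=-G,\qquad G=|r|^{-\beta}F(v).
\end{equation}
The function $\varphi=rQ$ satisfies $\varphi\sim\min(r,1)e^{-r}$, and $e^r\varphi$ has a positive limit. Implicit constants may depend on $b,p,A$. We write
\[
z^*(r)=\sup_t|z(t,r)|,\qquad W=r^{-\beta}(v^*)^\alpha .
\]
Fix $q$ with
\begin{equation}\label{q}
\max\Big(1,\frac{11}8-\frac b2+\frac\alpha8\Big)<q<\min(2,p),
\end{equation}
and then a sufficiently small $\sigma>0$. The values of $q$ and $\sigma$ chosen for $s_c=0$ also serve for nearby $p$, and $s_0$ is chosen after them.

For $a=a(r)$ smooth and bounded with its derivatives, and $a(0)=0$, we have the virial identity
\begin{equation}\label{virial}
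\frac d{dt}\Im\int_0^\infty a\bar vv_r=\int_0^\infty2a'|v_r|^2-\frac{a'''}2|v|^2-\frac{\alpha a'+2\beta a/r}{p+1}\,r^{-\beta}|v|^{p+1}.
\end{equation}

\subsection{Dispersive estimates}
On odd functions, the kernel of $e^{is\partial_r^2}$ is $O(\min(|s|^{-1/2},xy|s|^{-3/2}))$. The $H^1$ bound gives $|v|\lesssim\min(r^{1/2},1)$ and
\[
\sum_{L\in2^{\mathbb Z}}L^{1/2}\sup_t\int_L^{2L}|G|\,dr\lesssim1 .
\]
So Duhamel integrals over half-lines converge absolutely, with uniform tails. A solution is nonradiative exactly when
\begin{equation}\label{duh}
v(t)=i\int_0^\infty e^{is\partial_r^2}G(t-s)\,ds=-i\int_0^\infty e^{-is\partial_r^2}G(t+s)\,ds .
\end{equation}
Let $\Pi^\pm_\kappa$ be smooth Fourier multipliers in $r$, equal to $0$ for $\pm k\le\kappa$ and to $1$ for $\pm k\ge2\kappa$.

\begin{lem}\label{inout}
Let $\|v\|_{L^\infty H^1}\le A$, let $I\subset[0,\infty)$ be an interval and let $\kappa L\ge1$. For every $M$,
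\[
\Big\|\partial_r\Pi_\kappa^\pm\int_Ie^{\mp is\partial_r^2}G(t\pm s)ds\Big\|_{L^2(r\ge L)}\lesssim_M\frac1\kappa\int_{L/4}^\infty\sup_t\Big\||G_r|+\frac{|G|}r\Big\|_{L^2(r\ge y)}dy+\frac{\jb\kappa^2L^{3/2}}{(\kappa L)^M}.
\]
\end{lem}

\begin{proof}
Split $G(t\pm s)$ smoothly into parts supported in $|y|\ge(L+\kappa s)/4$ and in $|y|\le(L+\kappa s)/2$. Unitarity bounds the first part by the first term.

For the second part and $r\ge L$, the phase $k(r-y)\pm k^2s$ has derivative $\gtrsim r+|k|s$ on the support of $\Pi_\kappa^\pm$. Hence the $j$-th derivative of the kernel is $O(\kappa^{1+j}(\kappa(r+\kappa s))^{-M})$. Since $G$ is odd and $\int\min(|y|,1)|G|\,dy\lesssim1$, this gives the second term.
\end{proof}

\begin{lem}\label{decay}
A nonradiative solution satisfies, for $L,r\ge1$,
\[
\sup_t\|v_r\|_{L^2(r\ge L)}\lesssim L^{-1+\sigma},\qquad v^*\lesssim r^{-1/2+\sigma},\qquad W\lesssim r^{-2+\sigma}.
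\]
\end{lem}

\begin{proof}
Call the first quantity $N(L)$. Suppose $W\lesssim r^{-\beta_1}$ for some $\beta_1>1$, which is true for $\beta_1=\beta$. Apply Lemma \ref{inout} to \eqref{duh} with $\kappa=L^{-n}$, where $n<\min(1,\beta_1-1)$. Frequencies $|k|\le2\kappa$ contribute $O(\kappa)$, and $|G_r|\lesssim W(|v_r|+|v|/r)$. We get
\[
N(L)\lesssim L^{-n}+L^{-c}N(L/4),
\]
and so $N(L)\lesssim L^{-n}$. Then $v^*\lesssim r^{-n/2}$, and we may take $\beta_1=\beta+\alpha n/2$.

By iteration we reach every $n<\min(1,(\beta-1)/(1-\alpha/2)_+)$. This minimum equals $1$ when $s_c\ge0$, that is, when $\beta+\alpha/2\ge2$. It tends to $1$ as $s_c\to0^-$. The lemma follows for $s_0$ small, and we may also assume $\beta+\alpha/2\ge2-\sigma$.
\end{proof}

\subsection{Estimates in the time frequency}
A multiplier $m(\omega)$ acts on $e^{i\omega t}$ by multiplication. Let $P_\nu$, $P_{\le\nu}$, $P_{>\nu}$ be the usual smooth projections onto $|\omega|\sim\nu$, $|\omega|\lesssim\nu$, $|\omega|\gtrsim\nu$. Put $[z]_s(r)=\sup_\nu\nu^s(P_\nu z)^*(r)$, which is a H\"older seminorm in $t$. For $0<s<\min(2,p)$, $s\neq1$, the chain rule and interpolation give
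\begin{equation}\label{tame}
[G]_s\lesssim W[v]_s .
\end{equation}
We set $\sqrt\omega=-i|\omega|^{1/2}$ for $\omega<0$. The inequality $\|\check m\|_1^2\lesssim\|m\|_2\|m'\|_2$ shows that, on frequencies $|\omega|\sim k^2$ and for $d\ge0$, the multiplier $e^{-d\sqrt\omega}$ has norm on $L_t^\infty$ at most
\begin{equation}\label{mult}
Ce^{-ckd}\quad(\omega>0),\qquad\qquad C\jb{kd}^{1/2}\quad(\omega<0).
\end{equation}
Near the origin $W\lesssim r^{-2+c_0}$, where $c_0=2-b-\alpha/2>0$. Let $c_1=c_0/10$ and
\[
\w(r)=\min(r,1)^{\frac12-c_1},\qquad\|z\|_\X=\sup_r\frac{z^*}{\w},\qquad\|f\|_{\X'}=\int_0^\infty f^*\,\w\jb r^{1/2}dr .
\]
By Lemma \ref{decay}, $\|Wz\|_{\X'}\lesssim\|z\|_\X$.

\begin{lem}\label{green}
Let $v$ be nonradiative and $\nu=k^2$.
\begin{enumerate}
\item[(i)] $P_\nu v(x)=\int_0^\infty g\,P_\nu G(y)\,dy$, where $g$ is the multiplier
\[
g=\omega^{-1/2}e^{-\sqrt\omega\max(x,y)}\sinh\big(\sqrt\omega\min(x,y)\big).
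\]
For $\omega<0$ one may replace $g$ by $g_0=-1_{y>x}\,\omega^{-1/2}\sinh(\sqrt\omega(y-x))$.
\item[(ii)] $\|P_\nu v\|_\X\lesssim\nu^{-c}\|P_\nu G\|_{\X'}$ for $\nu\ge1$. The same holds for the pair $v_t-iv$, $G_t-iG$.
\item[(iii)] If $0<2d\le x$ and $kd\gtrsim1$, then
\[
(P_\nu v)^*(x)\lesssim e^{-ckd}\sup_{[x-2d,x-d]}v^*+\int_{x-2d}^\infty k^{-1}\jb{k(y-x)}^{1/2}(P_\nu G)^*dy .
\]
\item[(iv)] $[v]_q+v_t^*\lesssim\w$ and $v^*\lesssim r$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $g$ is the Fourier transform in $s$ of the first kernel in \eqref{duh}. Subtracting the two formulas in \eqref{duh} shows that $\int\sinh(y\sqrt\omega)P_\nu G\,dy=0$ on $\omega<0$. Since $g-g_0=\omega^{-1/2}e^{-x\sqrt\omega}\sinh(y\sqrt\omega)$, this proves (i).

For (ii), use $g_0$ if $\omega<0$ and $x\ge1$, and $g$ otherwise. By \eqref{mult}, the multiplier has norm $O(k^{-c_1}\w(x)\w(y)\jb y^{1/2})$.

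For (iii), use $g_0$ when $\omega<0$. When $\omega>0$, apply the Green function $e^{-\sqrt\omega|x-y|}/2\sqrt\omega$ of the line to $\chi v$, where $\chi$ rises from $0$ to $1$ on $[x-2d,x-d]$. The source of $\chi v$ is
\begin{equation}\label{comm}
\chi G+\chi''v-2(\chi'v)_r ,
\end{equation}
and we move the last derivative onto the Green function.

By (ii) and \eqref{tame}, a bound $[v]_s\lesssim\w$ implies $[v]_{s+c}\lesssim\w$. Starting from $\|G\|_{\X'}\lesssim1$ we reach $s=q>1$. Finally, $|v_{rr}|\lesssim1+r^{-2+c_0}|v|$ near $0$ and $v(t,0)=0$. Repeated integration improves $v^*\lesssim r^{1/2}$ to $v^*\lesssim r$.
\end{proof}

\begin{lem}\label{three}
Let $0<\mu_1<\mu_2<\mu_3$ and $R\ge4$. Suppose that $z$ is bounded and $|iz_t+z_{rr}|\le ae^{-\mu_3r}$ on $\R\times[1,R]$. Suppose that $|z|+|z_r|\le a$ for $1\le r\le2$, and $|z|+|z_r|\le a'$ for $R-1\le r\le R$. Then
\[
z^*\lesssim ae^{-\mu_1r}+a'e^{\mu_2(R-r)}\qquad(1\le r\le R),
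\]
with a constant independent of $R$.
\end{lem}

\begin{proof}
Cut $z$ off near $r=1$ and $r=R$. Split the frequencies smoothly, with a transition zone inside $(\mu_1^2,\mu_2^2)$. On the upper part use the Green function of the line, whose norm is $O(e^{-\mu_1|x-y|})$. On the lower part solve the ordinary differential equation from the right, that is, use $g_0$. Its norm is $O(1_{y>x}e^{\mu_2(y-x)})$, where the dyadic pieces with $\omega\le-1$ are summed by \eqref{mult}. Integrating these bounds against the source gives the result.
\end{proof}

\subsection{The linearized equation}
Put
\[
W_0=r^{-b}Q^\alpha,\qquad\mathcal L=\varphi^{-2}\partial_r\varphi^2\partial_r,\qquad\gamma=-\frac{rQ'}Q,\qquad\gamma_0=\frac{2-b}\alpha .
\]
Differentiating $Q_\omega$ in $\omega$ gives
\begin{equation}\label{scal}
(\mathcal L+\alpha W_0)(\gamma_0-\gamma)=2,\qquad\int_0^\infty\varphi^2(\gamma_0-\gamma)=-s_c\int_0^\infty\varphi^2 .
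\end{equation}

\begin{lem}\label{pos}
For $r_1>0$, the solution $Y_{r_1}$ of $(\mathcal L+\alpha W_0)Y=1$, $Y(r_1)=Y'(r_1)=0$, is positive on $(r_1,\infty)$. The solution $Y_0$ with $Y_0(0)=0$ is nonnegative.
\end{lem}

\begin{proof}
We first check that $\gamma'>0$. The function
\[
J=r^3\Big(Q'^2+\tfrac2{p+1}W_0Q^2-Q^2\Big)+r^2QQ'
\]
vanishes at $0$ and at $\infty$, and $J'=r^2Q^2\big[(\frac{6-2b}{p+1}-1)W_0-2\big]$. Since $W_0$ decreases, $J>0$. Therefore
\[
r\gamma'=\gamma^2-\gamma+r^2(W_0-1)>\frac J{rQ^2}>0 .
\]

Now put $Y_1=Y'/\gamma'$, $Y_2=Y+(\gamma_0-\gamma)Y_1$ and $Y_3=\gamma'Y_1'/(\alpha W_0)$. By \eqref{scal}, the equation reads
\[
Y_3+Y_2=\frac{1+2Y_1}{\alpha W_0}.
\]
Both $Y_1'$ and $Y_2'=(\gamma_0-\gamma)Y_1'$ are continuous multiples of $Y_3$. Differentiating, we obtain for a continuous function $h$
\[
Y_3'+hY_3=(1+2Y_1)\Big(\frac1{\alpha W_0}\Big)' .
\]
We have $Y_1(r_1)=0$ and $Y_3(r_1)>0$. As long as $Y_3>0$, the function $Y_1$ increases, so the right side is positive and $Y_3$ cannot reach zero. Hence $Y'>0$ on $(r_1,\infty)$. Finally, the Volterra form of the equation shows that $Y_{r_1}\to Y_0$ locally uniformly as $r_1\to0$.
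\end{proof}

\begin{lem}\label{linear}
Let $s_c\neq0$, let $m(t)$ be real and bounded, and let $\zeta$ solve
\[
i\zeta_t+\zeta_{rr}-\zeta+W_0(\zeta+\alpha\Re\zeta)=m(t)\varphi,\qquad\int_0^\infty\zeta\varphi\,dr=0 .
\]
If $\zeta^*\lesssim_\mu\min(r,1)e^{-\mu r}$ for every $\mu<1$, then $\zeta=0$.
\end{lem}

\begin{proof}
Suppose that $\omega_0>0$ lies in the time spectrum of $(\Re\zeta,\Im\zeta)$. Apply real multipliers with supports shrinking to $\pm\omega_0$, and remove the right side by adding a multiple of $i\varphi$. By the orthogonality condition, the resulting solutions are nonzero. Normalize them by $\sup\zeta^*/\min(r,1)=1$.

Apply Lemma \ref{three} to $e^{it}\zeta$ finitely many times, with $R\to\infty$. Each application raises the rate of decay by almost $\alpha$, as long as it stays below $1$. So the bounds $e^{-\mu r}$ hold uniformly. After translations in time we get a nonzero limit with spectrum $\{\pm\omega_0\}$. It gives a nonzero pair $f_1,f_2$, bounded at the origin, with
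\[
\mathcal Lf_2=\omega_0f_1,\qquad(\mathcal L+\alpha W_0)f_1=\omega_0f_2,\qquad\varphi f_j=O(e^{-\mu r})\quad(\mu<1).
\]
As $W_0$ decays exponentially, the solutions $(\varphi f_1,\varphi f_2)$ of this system have the asymptotics of the system with constant coefficients. The only one compatible with our bound is $(1,1)e^{-\sqrt{1+\omega_0}\,r}$. So we may take $f_1,f_2$ real and positive for large $r$.

The function $n(r)=\int_r^\infty\varphi^2f_1=-\varphi^2f_2'/\omega_0$ vanishes at $0$. Let $r_1\ge0$ be its last zero. Then $f_2>0$ on $(r_1,\infty)$. Since $\varphi Y_{r_1}=O(e^r)$, integration by parts and Lemma \ref{pos} give
\[
0=n(r_1)=\int_{r_1}^\infty\varphi^2f_1\,(\mathcal L+\alpha W_0)Y_{r_1}=\omega_0\int_{r_1}^\infty\varphi^2f_2Y_{r_1}>0,
\]
which is absurd.

So $\zeta$ does not depend on $t$. Then $\Im\zeta$ is a multiple of $\varphi$, hence zero. Moreover $\Re\zeta/\varphi=c(\gamma_0-\gamma)+f$, where $(\mathcal L+\alpha W_0)f=0$ and $f$ is bounded. If $f\not\equiv0$, then $Y_0=\frac12(\gamma_0-\gamma)-c'f$ tends to $-\infty$, contrary to Lemma \ref{pos}. Thus $f=0$, and $c=0$ by \eqref{scal}.
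\end{proof}

\section{Proof of the Liouville theorem}

Suppose that the theorem fails for a sequence $v=v_n$ with $\eta=\eta_n\to0$. We omit the index $n$ and pass to subsequences freely.

By Lemmas \ref{decay} and \ref{green}(iv), the distance from $v(t)$ to $\{e^{i\theta}\varphi\}$ tends to zero in $\dot H^1\cap L^\infty$ and in $C^1_{\rm loc}$, uniformly in $t$. Since $E[Q]\neq0$, we may rescale so that $v$ has the same energy as $\varphi$. Define $\theta(t)$ by $\int_0^\infty e^{-i\theta}v\varphi>0$, and put
\[
z=v-e^{i\theta}\varphi,\qquad\zeta=e^{-i\theta}z .
\]
Fix a small absolute constant $\eta_0>0$. Let $R_0\le\infty$ be the first positive radius at which $z^*=\eta_0\varphi$, and set
\[
\delta=\sup_{r<R_0}\frac{z^*}{\min(r,1)},\qquad R=\min(R_0,\log^2\delta),\qquad\epsilon=e^{-R},\qquad x=r-R .
\]
We have $\delta>0$, since $v$ is not a standing wave of the stated form. Also $\delta\to0$, $R\to\infty$ and $\epsilon\lesssim\delta$.

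\subsection{The exterior region}

\begin{lem}\label{ext}
For $x\ge-2$,
\begin{equation}\label{extb}
v^*+\jb x^{1-C\sigma}v_r^*+\jb x^{2-C\sigma}(v_t^*+v_{rr}^*)\lesssim\epsilon\jb x^{5/4},
\end{equation}
and for $L\ge-2$,
\begin{equation}\label{far}
\int_L^\infty\jb x^{1/2}[G]_q\,dx\lesssim\epsilon^p\jb L^{-c}.
\end{equation}
For each $L\ge1$ there is a solution $U_L$ of $iU_t+U_{xx}=0$ on $-1\le x\le L$ such that
\begin{equation}\label{UL}
|v-U_L|\lesssim\epsilon^pL^C,\qquad|\partial_x^i\partial_t^jU_L|\lesssim_{i,j}\epsilon L^2\jb x^{-i-2j}.
\end{equation}
\end{lem}

\begin{proof}
Let $B=\epsilon+\sup_{x\ge0}v^*\jb x^{-5/4}$. Lemma \ref{decay} gives $B\to0$. Recall that $v^*\lesssim\epsilon$ on bounded subsets of $x\le0$.

\textbf{Step 1. Derivatives.} By Lemma \ref{green}(iii) and \eqref{tame}, for $4\le L\le x\le2L$ and $0<\ell\le L$,
\begin{equation}\label{hold}
[v]_q(x)\lesssim\ell^{-2q}BL^{5/4}+\int_{L/2}^\infty(\ell y)^{1/2}W[v]_q\,dy .
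\end{equation}
Let $h(x)=\sup_{y\ge x}[v]_q$, which is $O(1)$. Taking for $\ell$ a small multiple of $L^{1-2\sigma}$, we get
\[
h(L)\le CBL^{5/4-2q+C\sigma}+\tfrac1{100}h(L/2).
\]
For bounded $x$ we use Lemma \ref{green}(iii) with $d=1$. Here $W\lesssim\epsilon^\alpha$ on bounded subsets of $x\le0$, and $\int_0^\infty\jb y^{1/2}W\,dy=o(1)$. Hence $h(x)\lesssim B+\epsilon^\alpha h(x-2)$ for each fixed $x\le0$. Finitely many iterations give $h(-2)\lesssim B$, and then
\begin{equation}\label{hold2}
[v]_q\lesssim B\jb x^{5/4-2q+C\sigma}.
\end{equation}
By interpolation and the equation, \eqref{extb} holds with $B$ in place of $\epsilon$.

\textbf{Step 2. The supremum is not reached too far away.} Assume $B>2\epsilon$. Choose $t_0$ and $x_0\ge0$ with $|v(t_0,x_0)|\ge\frac14BL^{5/4}$, where $L=\jb{x_0}$. We claim that
\begin{equation}\label{notfar}
BL^{7/4}\lesssim L^{-1/250}.
\end{equation}
If $L\le R^{0.99}$, this follows from $v^*\lesssim R^{-1/2+\sigma}$.

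Otherwise use \eqref{virial} with $a=\chi r^{-1/4}$, where $\chi$ rises from $0$ to $1$ on $-1\le x\le0$. Put
\[
Z=\Im\int a\bar vv_r,\qquad\mathcal D=\int\chi\big(r^{-5/4}|v_r|^2+r^{-13/4}|v|^2\big).
\]
Terms in which $\chi$ is differentiated are $O(B^2)$. The remaining nonlinear term is nonpositive, since $2\beta>\alpha/4$. The quadratic terms are
\[
-\tfrac12\int\chi r^{-5/4}|v_r|^2+\tfrac{45}{128}\int\chi r^{-13/4}|v|^2,
\]
and the constant in Hardy's inequality between these two integrals is $81/64$. Hence $Z'\le-c\mathcal D+CB^2$.

Splitting the integral at $r=T^{1/2}$ and using Lemma \ref{decay}, we get $|Z|\lesssim T\mathcal D+T^{-5/8+\sigma}$ for $T\ge1$. Therefore
\[
Z'\le-c|Z|/T+C(B^2+T^{-13/8+\sigma}).
\]
As $Z$ is bounded on all of $\R$, this forces $|Z|\lesssim TB^2+T^{-5/8+\sigma}$. The same bound then holds for $\int_{t_0}^{t_0+T}\mathcal D$.

By Step 1, $|v|\gtrsim BL^{5/4}$ on a box at $(t_0,x_0)$ with sides $L^{2-C\sigma}$ and $L^{1-C\sigma}$, and on this box $r\lesssim L^{1/0.99}$. With $T=L^{2.2}$ we obtain
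\[
B^2L^{2.21}\lesssim B^2L^{2.2}+L^{-1.37}.
\]
Since $L\to\infty$ in this case, $B\lesssim L^{-1.79}$, and \eqref{notfar} follows.

\textbf{Step 3. The bound $B\lesssim\epsilon$.} For $\vartheta=\min(\alpha,\frac1{10})$ we have $\jb y^2W\lesssim(B\jb y^{7/4})^\vartheta\jb y^\sigma$. By \eqref{notfar}, $B\to0$ and the smallness of $\sigma$, we have $(BL^{7/4})^\vartheta L^{C\sigma}\to0$. This has two consequences. First, $\int_{-2}^L\jb yW\,dy\to0$. Second, \eqref{hold} with $\ell\sim L$, together with \eqref{hold2}, gives $[v]_q(x_0)\lesssim BL^{5/4-2q}$.

So for a large constant $K$ and $\nu=K^2L^{-2}$,
\[
|P_{>\nu}v(t_0,x_0)|\le\tfrac18BL^{5/4}.
\]
The function $P_{\le\nu}v$ solves an ordinary differential equation in $x$ whose linear part has norm $O(\nu)$. Its Cauchy data at $x=-1$ are $O_K(\epsilon)$. Hence
\[
|P_{\le\nu}v(t_0,x_0)|\lesssim_K\epsilon L+BL^{5/4}\int_{-2}^L\jb yW\,dy .
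\]
These estimates give $B\lesssim\epsilon$, and thus \eqref{extb}. Estimate \eqref{far} follows from \eqref{tame}, \eqref{hold2} and \eqref{q}.

\textbf{Step 4. The free approximation.} On frequencies $|\omega|\lesssim L^{-2}$, let $U_L$ be the free solution with the Cauchy data of $v$ at $x=-1$. On the higher positive frequencies, let it be the Green function of the line applied to the last two terms of \eqref{comm}, with $\chi'$ supported in $(-3,-2)$. On the remaining negative frequencies, let it be zero. The derivative bounds follow from \eqref{mult}. The difference $v-U_L$ consists of the terms containing $G$, which are $O(\epsilon^pL^C)$ by \eqref{extb}, \eqref{far} and Lemma \ref{green}(i).
\end{proof}

\subsection{The transition radius}

\begin{lem}\label{trans}
We have $R\lesssim\log(1/\delta)$; in particular $R=R_0$. For some $\mu<1$ and each fixed $x\le0$,
\begin{equation}\label{left}
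\limsup_{n\to\infty}\epsilon^{-1}z^*(R+x)\le Ce^{-\mu x},
\end{equation}
with $C$ independent of $x$.
\end{lem}

\begin{proof}
The function $\zeta$ solves
\begin{equation}\label{zeta}
i\zeta_t+\zeta_{rr}-\zeta=(\theta'-1)(\varphi+\zeta)-r^{-\beta}\big(F(\varphi+\zeta)-F(\varphi)\big).
\end{equation}
Pairing the real part with $\varphi$ gives $|\theta'-1|\lesssim\delta$.

Put $v'=v_t-iv$. On $r\le R$ we have $|G_t-iG|\lesssim W|v'|$ and $|P_{\le\nu}v'|\lesssim\nu\delta\w$. By Lemma \ref{green}(ii) and \eqref{far},
\[
\|1_{r\le R}v'\|_\X\lesssim\nu\delta+\nu^{-c}\|1_{r\le R}v'\|_\X+R\epsilon^p .
\]
Fixing $\nu$ large, we get $|\zeta_t|\lesssim\delta$ and $|\zeta_{rr}|\lesssim\delta(1+r^{1-b})$ on $r\le R$. Moreover,
\begin{equation}\label{zsource}
|iz_t+z_{rr}|\lesssim e^{-\alpha r}|z|+\delta e^{-r}\qquad(1\le r\le R).
\end{equation}
Lemma \ref{three} is thus available with $a'\sim\epsilon$.

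Suppose that $R/\log(1/\delta)\to\infty$. Then $\epsilon e^{\mu_2R}\le\delta$ for every fixed $\mu_2<1$ and large $n$. Starting from $z^*\le\delta$, finitely many applications of Lemma \ref{three} give $z^*\lesssim_\mu\delta e^{-\mu r}$ on $[1,R]$ for each $\mu<1$. On $[R,R_0]$ we have $z^*\lesssim\epsilon=o(\delta)$. So the supremum defining $\delta$ is approached at bounded $r$. After translations in time, $\zeta/\delta$ converges to a nonzero solution of the equation in Lemma \ref{linear}, with the decay required there and with $\Im\int\zeta\varphi=0$.

Equality of the energies gives
\[
\Big|\Re\int\zeta\varphi\Big|\lesssim\int|\zeta\zeta_{rr}|+(W+W_0)|\zeta|^2 .
\]
The region $r\le R$ contributes $O(R\delta^2)=o(\delta)$. By Lemma \ref{decay} and \eqref{extb}, the region $r\ge R$ contributes at most
\[
C\epsilon\int_0^\infty\min\big(\epsilon\jb x^{5/4},\jb x^{-1/2+\sigma}\big)\jb x^{-3/4+C\sigma}dx=o(\delta).
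\]
So the limit satisfies $\int\zeta\varphi=0$, which contradicts Lemma \ref{linear}.

Hence $R\le C_0\log(1/\delta)$. Since $|z|\lesssim\min(\delta,e^{-r})$ on $[1,R]$, the right side of \eqref{zsource} is $O(\delta^{\min(\alpha,1)}e^{-r})$. Lemma \ref{three}, with $C_0(1-\mu_1)<\min(\alpha,1)$ and $\mu=\mu_2\in(\mu_1,1)$, gives \eqref{left}.
\end{proof}

\subsection{Existence of a zero}
Let $\mathcal U$ be the set of subsequential limits of $\epsilon^{-1}v(t_n+t,R+x)$, over all sequences $t_n$. It is compact and invariant under time translations. Each $U\in\mathcal U$ solves $iU_t+U_{xx}=0$ on $\R^2$, and
\begin{equation}\label{U}
U=\kappa e^{it-x}+Z,\qquad|\kappa|=\lim_{r\to\infty}e^r\varphi .
\end{equation}
For $x\le0$ we have $|Z|\le\eta_0|\kappa|e^{-x}$ and $|Z|\lesssim e^{-\mu x}$. For $x\ge0$ we have $|Z|\lesssim\jb x^{5/4}$. Since $R=R_0$, some $U\in\mathcal U$ has $Z\ne0$.

The function $Z$ has no negative frequencies, by Lemma \ref{green}(i) and \eqref{far}. It has no frequencies above $\mu^2$, by the Green function of the line and the growth bounds. So its spectrum lies in $[0,\mu^2]$, and $U$ is entire in $(t,x)$. We write $\tilde U(t,x)=\overline{U(\bar t,\bar x)}$.

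We need the structure of $U$ near a real zero, which we take as the origin. Give $t$ degree two and $x$ degree one. The lowest homogeneous part of $U$ is a multiple of
\[
S_d(t,x)=e^{it\partial_x^2}x^d=\prod_{j=1}^d\big(x-h_j\sqrt{-2it}\,\big),
\]
where the $h_j$ are the simple real zeros of the Hermite polynomial $H_d$ for the weight $e^{-y^2/2}$. So $U(t,\cdot)$ has roots asymptotic to $h_j\sqrt{-2it}$ for each $h_j\ne0$. For real $t\neq0$ these are neither real nor conjugate to a root. If $d$ is odd there is one more root $\xi(t)=o(|t|^{1/2})$, which is single-valued and hence holomorphic.

We call the zero \emph{nodal} if $d$ is odd and $\xi$ is real for real $t$. Otherwise the zero is isolated in $\R^2$, and the germs $U,\tilde U$ have no common factor. In that case they generate an ideal of finite codimension $m_0$. This persists at the level of jets, by linear algebra. That is, if the jet of order $m_0+1$ of a smooth function $V$ is close to that of $U$, then
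\begin{equation}\label{jet}
a_0(t)=a_1V+a_2\tilde V+O(|(t,x)|^{m_0+2}),
\end{equation}
where $a_0$ is a polynomial of degree at most $m_0$ and norm one, and $a_1,a_2$ are polynomials with bounded coefficients. Restricting \eqref{jet} to a curve $x=\xi(t)$ shows that the origin is not a nodal zero of $V$. So limits of nodal zeros are nodal.

\begin{lem}\label{zero}
Some $U\in\mathcal U$ has an isolated real zero, with $x>0$, around which its winding number is not zero.
\end{lem}

\begin{proof}
By \eqref{U}, $U(\cdot,x)$ never vanishes identically. It has no zeros in $\Im t\le0$ when $x\le0$. For bounded $x$, the imaginary parts of its zeros are bounded below.

Let $x_*\le\infty$ be the infimum of $x$ over all nodal zeros of all members of $\mathcal U$. We claim that $U(t_1,x_1)=0$ for some $U\in\mathcal U$, some real $x_1<x_*$ and some $t_1$ with $\Im t_1<0$.

If $x_*<\infty$, it is attained. The corresponding nodal curve $x=x_*+\xi(t)$ is not constant, and $\xi$ has a local minimum at the given zero. For $x_1$ slightly below $x_*$, the equation $\xi(t)=x_1-x_*$ has a pair of nonreal conjugate solutions, which proves the claim.

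If $x_*=\infty$, take $U$ with $Z\neq0$, and let $\omega_0<1$ be the bottom of its spectrum. Suppose that no $U(\cdot,x)$ has a zero in $\Im t<0$. For a bounded entire function of exponential type whose spectrum has convex hull $[a,a']$ and whose zeros are $t_j$, Hadamard's factorization gives, on the real line,
\[
\Im\frac{f'}f=\frac{a+a'}2+\sum_j\frac{\Im t_j}{|t-t_j|^2}
\]
(see \cite{Le}). Thus $\Re(\bar UU_{xx})=\Im(\bar UU_t)\ge\omega_1|U|^2$, where $\omega_1=(1+\omega_0)/2$. It follows that $|U|_{xx}\ge\omega_1|U|$. As $U$ grows at most polynomially for $x\ge0$, we get $|U|+|U_x|\lesssim e^{-\sqrt{\omega_1}x}$ there. Solving the equation from $x=+\infty$ then shows that $U$ has no spectrum below $\omega_1$. This contradicts $\omega_0<\omega_1$, and proves the claim.

Now decrease $x$ from $x_1$, and continue the zero as a continuous branch $t(x)$ in $\Im t\le0$ for as long as possible. By compactness of $\mathcal U$ and Rouch\'e's theorem, such a branch is uniformly continuous. It therefore ends at a point $(t_0,x_0)$ with $0<x_0<x_1$ and $t_0$ real. All real zeros with $x<x_*$ are isolated. So for $x$ slightly above $x_0$, there is a zero near $t_0$ in $\Im t<0$. For $x$ slightly below $x_0$ there is none, by maximality. By the argument principle, the winding number around a thin rectangle centered at $(t_0,x_0)$ is, up to sign, the difference of these two counts.
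\end{proof}

Fix such a $U$, and a constant $L$ so large that its zero lies in $x<L-1$. By \eqref{UL}, suitable time translates of $U_L/\epsilon$ converge to $U$ in $C^\infty$ near this zero. They must vanish at points that converge to it. We denote these zeros of $U_L$ by $(t_n,r_n)$.

\subsection{Radiation cannot cancel}
From now on distances and balls refer to the metric $|t-t'|^{1/2}+|r-r'|$. A \emph{Schr\"odinger polynomial} is a polynomial solution $S$ of $iS_t+S_{xx}=0$. Let $\mathcal B(S)\subset\R^2$ consist of the real parts of the isolated points of the complex sets $\{S=S_x=0\}$ and $\{S=\tilde S=0\}$. If $\deg S\le D$, B\'ezout's theorem gives $\#\mathcal B(S)\le2D^2$.

\begin{lem}\label{quiet}
For each $D$ there is $C_D$ with the following property. Let $S$ be a Schr\"odinger polynomial of degree at most $D$, and suppose that $\mathcal B(S)$ misses the ball of radius $C_D$ about the origin. If $\psi$ is supported in the unit ball, then for every $M$
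\[
\Big|\iint\psi F(S)e^{i(k^2t+kx)}dx\,dt\Big|\lesssim_{D,M}\jb k^{-M}\|\psi\|_{C^M}\sup_{|t|,|x|\le1}|S|^p .
\]
\end{lem}

\begin{proof}
If a Schr\"odinger polynomial has degree $d\ge2$ in $x$, its discriminant in $x$ is a nonconstant polynomial in $t$, as one sees from its leading part $S_d$. So $\{S=S_x=0\}$ is finite and nonempty, and its points persist under perturbation. By compactness, for $C_D$ large the normalized polynomial $S$ is as close as we wish to an affine function of $x$. There are then two cases.

In the first case, $S$ has no zeros in the complex polydisc $|t|,|x|\le2$. Then $F(S)=S^{1+\alpha/2}\tilde S^{\alpha/2}$ is holomorphic there, and we integrate by parts in $t$.

In the second case, $S=(x-\xi(t))S'$ on $|t|,|x|\le4$, where $S'$ has no zeros and $|\xi|\le3$. The function $F(S')$ is smooth as before. The holomorphic function $s=(\xi-\tilde\xi)/2i$ either vanishes identically or has no zeros, because an isolated zero would give a point of $\mathcal B(S)$. If it has no zeros, Harnack's inequality for $\log(4/|s|)$ gives
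\[
|s^{(j)}|\lesssim|s|\log^j(4/|s|)\qquad(|t|\le1).
\]
Consequently $|\partial_t^jF(y-is(t))|\lesssim_j1$ for bounded real $y$, whether or not $s\equiv0$. We substitute $y=x-\Re\xi(t)$ and integrate by parts in $t$, with phase $k^2t+k\Re\xi(t)$.
\end{proof}

The next proposition turns the global condition \eqref{duh} into a local one.

\begin{pro}\label{local}
There is a sequence $\lambda=\lambda_n$, with $R^C\le\lambda\le\epsilon^{-1/C}$ for every $C$ and large $n$, for which the following holds. Let $C_1$ be large, let $\tau>0$ be small, let $M$ be arbitrary, and put $\Lambda=\lambda^{C_1}$. Then there are $\tau'>0$, numbers $\rho\in[\Lambda^{\tau'},\Lambda^\tau]$, and smooth cutoffs $\chi$ at scale $\rho/\Lambda$, equal to one on the ball of radius $\rho/\Lambda$ about $(t_n,r_n)$, such that for large $n$
\[
\Big|\iint\chi\,G\,e^{i(\Lambda^2t+\Lambda r)}dr\,dt\Big|\le\epsilon^p\Lambda^{-M}.
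\]
\end{pro}

\begin{proof}
\textbf{Step 1. The interior region.} For $\lambda_1$ large put $v_1=P_{\le\lambda_1}v$. On $r\le R$ we have $|v_1-e^{i\theta}\varphi|\le\varphi/2$, because $\eta_0$ is small. Also $|\partial_t^jv_1|\lesssim\lambda_1^j\varphi$. As $F$ is smooth away from zero, for every $j$ and $\lambda_2\geq\lambda_1$,
\begin{equation}\label{smooth}
|P_{>\lambda_2}F(v_1)|+\varphi|P_{>\lambda_2}DF(v_1)|\lesssim_j(\lambda_1/\lambda_2)^j\varphi^p\qquad(r\le R).
\end{equation}
Lemma \ref{green}(ii) and \eqref{far} give
\[
\|P_{>\lambda_2}v\|_\X\lesssim_j\lambda_2^{-c}\big(\|P_{>\lambda_1}v\|_\X+(\lambda_1/\lambda_2)^j+R\epsilon^p\big).
\]
Fix $a>0$, and iterate this along a long finite geometric progression from $\epsilon^{-a/2}$ to $\epsilon^{-a}$. The result is $\|P_{>\epsilon^{-a}}v\|_\X\le\epsilon^p$ for large $n$.

Letting $a=a_n\to0$ slowly, we obtain $\lambda=\epsilon^{-a_n}$ of the required size with two properties. First, $w=P_{>\lambda}v$ satisfies $\|w\|_\X\le\epsilon^p$. Second, for $\lambda_1=\lambda$ and $\lambda_2=\lambda^2$, the left side of \eqref{smooth} is at most $\epsilon^{2p}\varphi^p$.

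Let $J_m=[2^{-m}\Lambda,2^m\Lambda]$. Let $P^m$ be a smooth multiplier equal to one for $|\omega|^{1/2}\in J_m$ and supported where $|\omega|^{1/2}\in J_{m+1}$. Only finitely many $m$ will occur, and constants may depend on them. Put
\[
b_m=\|1_{r\le R/2}P^mv\|_\X .
\]
On $r\le R$ we have $|w|/\varphi\lesssim\min(1,\epsilon^\alpha/\min(r,1))$, and
\[
F(v)=F(v_1)+DF(v_1)w+O\big(\varphi^\alpha|w|(|w|/\varphi)^{c}\big)
\]
for a small $c>0$. The coefficient $DF(v_1)$ has frequencies $\lesssim\lambda^2\ll\Lambda^2$, up to the error above. Moreover $\varphi\lesssim\epsilon^{1/2}$ for $r\ge R/2$. Therefore
\begin{equation}\label{inner}
\|1_{r\le R/2}P^mG\|_{\X'}\lesssim b_{m+2}+\epsilon^{p+c},\qquad\|1_{R/2\le r\le R}P^mG\|_{\X'}\lesssim\epsilon^{p+c}.
\end{equation}

Call a term \emph{negligible} if it is $O(\epsilon^p\Lambda^{-M-1})$. Note that $\epsilon^{p+c}$ times any fixed power of $\lambda$ is negligible. We next choose $K$ large, then $D$ large, then $\tau'$ small.

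\textbf{Step 2. The exterior source is sparse.} Let $\chi_0$ be a smooth cutoff to $-1\le x\le2\lambda^K$, equal to one on $-\frac12\le x\le\lambda^K$. Cover this region, with bounded overlap, by balls of radius $\jb x/\lambda$. On the double of each ball, replace $v$ by the Taylor polynomial of weighted degree $D$ of $U_{4\lambda^K}$. This is a Schr\"odinger polynomial $S$. By \eqref{UL}, the resulting error in $G$ is $O(\epsilon^p\lambda^{CK-D})$.

Call \emph{bad} the points of $\mathcal B(S)$ in the doubled ball, and also the point $(t_n,r_n)$. A ball of radius $2r/\lambda^2$ centered at $(t,r)$ contains at most $D'=D'(D)$ bad points. The number of bad points with $r\sim L$ in a time interval of length $T$ is
\begin{equation}\label{count}
O\big(\lambda^6(1+T/L^2)\big).
\end{equation}

Define $\tau'$ by $100^{D'+1}\tau'=\tau$. For each bad point there is a number $\rho=\Lambda^{100^l\tau'}$, $0\le l\le D'$, such that no bad point lies at a distance in $(\rho/\Lambda,\rho^{100}/\Lambda]$ from it. Select points in order of decreasing $\rho$, skipping those already covered. We get centers $(t_j,r_j)$ and numbers $\rho_j$ such that the balls of radii $\rho_j/\Lambda$ cover the bad points, and distinct centers are at distance at least $\max(\rho_i,\rho_j)^{100}/\Lambda$.

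Let $\chi_j$ be a smooth cutoff to four times the $j$-th ball, equal to one on its double. Put
\[
c_j(k)=\iint\chi_j\chi_0G\,e^{i(k^2(t-t_j)+k(r-r_j))}dr\,dt,\qquad\mu_m=\sup_j\sup_{|k|\in J_m}r_j^{-1/2}|c_j(k)| .
\]
It suffices to show that $\mu_0$ is negligible.

Each derivative of $c_j$ costs a factor $\rho_j^2/\Lambda$. So on intervals of length $\Lambda\rho_j^{-3}$, the function $c_j$ is a polynomial of bounded degree, up to an error that is $\epsilon^p$ times an arbitrarily large negative power of $\Lambda$. Up to such errors,
\begin{equation}\label{cder}
|c_j'(k)|\lesssim\rho_j^3\Lambda^{-1}r_j^{1/2}\mu_{m+1}\qquad(|k|\in J_m).
\end{equation}

\textbf{Step 3. Testing with wave packets.} Let $\psi$ be supported in $|k|\in J_{m+1}$ and smooth at scale $\Lambda^{1-4\tau}$. Put $\|\psi\|=\|\psi\|_\infty+\|\psi'\|_1$. For $|r_0|\le3\lambda^K$ let
\[
h(t,r)=\int\psi(k)e^{i(k^2(t-t_0)+k(r-r_0))}dk .
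\]
When $r+|r_0|\ge1$, this function decays rapidly outside the window $|t-t_0|\le C(r+|r_0|)/\Lambda$. By \eqref{far} and \eqref{mult}, the pairing of $h$ with the part of $G$ in $x\ge\lambda^K$ is negligible if $K$ is large.

Cut $(1-\sum\chi_j)\chi_0G$ into pieces of size $\Lambda^{-1+\tau'/2}$. By Lemma \ref{quiet}, rescaled, each piece contributes $\epsilon^p$ times an arbitrarily large negative power of $\Lambda$, apart from the Taylor error of Step 2. The window contains only polynomially many pieces. So the total is negligible if $D$ is large.

There remain the terms
\[
T_j=\int\psi(k)c_j(k)e^{i(k^2(t_j-t_0)+k(r_j-r_0))}dk .
\]
Let $d_j$ be the distance from $(t_0,r_0)$ to $(t_j,r_j)$. Van der Corput's lemma and \eqref{cder} give
\begin{equation}\label{Tj}
|T_j|\lesssim\|\psi\|\Lambda\rho_j^3r_j^{1/2}\mu_{m+2}(1+\Lambda d_j)^{-1/2}.
\end{equation}
Call $j$ \emph{distant} if $d_j\ge\max(r_j,|r_0|)/\lambda^2$. Summing \eqref{Tj} over the window by means of \eqref{count}, we find
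\begin{equation}\label{dist}
\sum_{j\text{ distant}}|T_j|\lesssim\|\psi\|\Lambda^{1/2+3\tau}\lambda^8\jb{r_0}^{1/2}\mu_{m+2}+\text{negligible}.
\end{equation}

\textbf{Step 4. Closing the estimates.} We first bound $P^mv(t_0,r)$ for $r\le R/2$, using the multiplier $g$ of Lemma \ref{green}(i). By \eqref{inner}, sources in $y\le R$ contribute $O(R\Lambda^{-c}b_{m+2}\w(r))$, up to negligible terms.

For sources in $y\ge R-1$, the positive frequencies are exponentially small in $\Lambda$. The negative ones give the pairing of $G$ with
\[
\int\psi_0(k)\sin(kr)e^{i(k^2(t-t_0)+ky)}dk,
\]
where $\psi_0$ is a bump function at scale $\Lambda$. If $\Lambda r\le1$ we put $\sin(kr)$ into $\psi$ and take $r_0=0$. Otherwise we expand the sine and take $r_0=\pm r$. In both cases $\|\psi\|\lesssim\Lambda^{1/2-c_1}\w(r)$ and every $j$ is distant. So \eqref{dist} gives
\begin{equation}\label{bm}
b_m\lesssim R\Lambda^{-c}b_{m+2}+\Lambda^{1-c_1+3\tau}\lambda^9\mu_{m+2}+\text{negligible}.
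\end{equation}

Next fix $i$ and $|k_0|\in J_m$. Let $\psi$ be a bump function with integral one, supported in $|k-k_0|\le\Lambda\rho_i^{-4}$. Then $\|\psi\|\lesssim\rho_i^4/\Lambda$. By \eqref{duh}, the pairing of $G$ with
\[
h_0(t,r)=2i\int\psi(k)e^{i(k^2(t-t_i)-kr_i)}\sin(kr)\,dk
\]
is zero. This function is the difference of two packets centered at $(t_i,\pm r_i)$. The contributions to the pairing are as follows.
\begin{itemize}
\item For the first packet, $T_i=c_i(k_0)+O(\rho_i^{-1}r_i^{1/2}\mu_{m+2})$, by \eqref{cder}.
\item There are at most $D'$ other indices that are not distant for this packet. By \eqref{Tj} and the separation of the centers, each contributes $O(\Lambda^{-\tau'}r_i^{1/2}\mu_{m+2})$.
\item Every index is distant for the second packet. By \eqref{dist}, the distant indices of both packets contribute $O(\Lambda^{-1/2+7\tau}\lambda^8r_i^{1/2}\mu_{m+2})$.
\item For $r\le R/2$, van der Corput's lemma and the length of the window give
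\[
\int|h_0|\,dt\lesssim\rho_i^4\min(1,\Lambda r)\Lambda^{-3/2}r_i^{1/2}.
\]
By \eqref{inner}, the region $r\le R$ contributes $O(\Lambda^{-1-c_1+4\tau}r_i^{1/2}b_{m+3})$, up to negligible terms.
\end{itemize}
Put $\Theta_m=\mu_m+b_m/\Lambda$. For $C_1$ large and $\tau$ small, these bounds and \eqref{bm} give
\[
\Theta_m\lesssim\Lambda^{-\tau'}(\Theta_{m+2}+\Theta_{m+3})+\text{negligible}.
\]
Trivially $\Theta_m\lesssim\epsilon^p\lambda^{CK}$. After finitely many iterations, $\Theta_0$ is negligible. We take for $\chi$ the cutoff $\chi_j$ whose ball covers $(t_n,r_n)$.
\end{proof}

\subsection{A zero radiates}
For $d\ge2$ and real $x\neq0$, the function $t\mapsto F(S_d)=S_d(S_d\tilde S_d)^{\alpha/2}$ extends holomorphically to the upper half-plane slit along $i[x^2/(2\max h_j^2),\infty)$. So the oscillatory integral $\int F(S_d)e^{it}dt$ may be taken along the wedge $\Im t=|\Re t|+cx^2$, and it is $O(e^{-c'x^2})$. Define
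\[
c_d(\alpha)=\int_\R e^{ix}\Big(\int F(S_d)e^{it}dt\Big)dx .
\]

\begin{lem}\label{cd}
The function $c_d$ is analytic on $(-1,\infty)$, and $c_d'(0)\ne0$. Hence the set
\[
\mathcal E=\mathbb Q\cup\bigcup_{d\ge2}\{1+\alpha:\ \alpha>0,\ c_d(\alpha)=0\}
\]
is countable.
\end{lem}

\begin{proof}
Analyticity follows from the integral over the wedge. Differentiating at $\alpha=0$ produces $\frac12S_d\log(S_d\tilde S_d)$. The factors of this product that vanish in the upper half-plane are $x^2+2ih_j^2t$, $h_j>0$. Collapsing the wedge onto the slit gives
\[
c_d'(0)=-\pi\sum_{h_j>0}\int_0^\infty m_j(s)\,ds,\qquad m_j(s)=\int_{-h_jy}^{h_jy}y^dH_d(x/y)e^{-s+ix}dx,\quad y=\sqrt{2s}.
\]
The polynomial $y^dH_d(x/y)$ solves the backward heat equation in $(s,x)$ and vanishes at the endpoints. The function $e^{-s+ix}$ solves the forward one. Hence
\[
m_j'(s)=-\big[y^{d-1}H_d'(x/y)e^{-s+ix}\big]_{x=-h_jy}^{x=h_jy},
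\]
and
\[
\int_0^\infty m_j=-\int_0^\infty sm_j'=\frac{H_d'(h_j)}2\int_\R y^{d+2}e^{ih_jy-y^2/2}dy=\sqrt{\frac\pi2}\,i^{d+2}H_d'(h_j)H_{d+2}(h_j)e^{-h_j^2/2}.
\]
The recurrence relations give $H_{d+2}(h_j)=-h_jH_d'(h_j)$. So all terms of the sum are positive multiples of $i^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Let $V(t,x)=\epsilon^{-1}U_L(t_n+t,r_n+x)$. Then $V(0,0)=0$, and $V$ converges in $C^\infty$ to $U$ near the zero of Lemma \ref{zero}.

Write $O(\lambda^{-\infty})$ for sequences that are $O(\lambda^{-C})$ for every $C$. Let $d\ge1$ be the first index such that $a=\partial_x^dV(0,0)/d!$ is not $O(\lambda^{-\infty})$. It exists because $U\not\equiv0$. Along a subsequence, $|a|\ge\lambda^{-C}$. In this proof, exponents called $C$ do not depend on $C_1$, $\tau$ or $M$.

Put $\ell=\rho/\Lambda$. We take $C_1$ large and $\tau$ small, so that errors of relative size $\lambda^C\rho^C\ell$ tend to zero. By Proposition \ref{local} and \eqref{UL},
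\begin{equation}\label{upper}
\mathcal I:=\iint\chi\,(1+x/r_n)^{-\beta}F(V)e^{i(\Lambda^2t+\Lambda x)}dx\,dt=O(\Lambda^{-M+1})
\end{equation}
for every $M$. We will show that this is false.

\textbf{Case $d\ge2$.} On the support of $\chi$ we have $V=aS_d+O(\ell^{d+1})+O(\lambda^{-\infty})$. Replace $V$ by $aS_d$ and rescale by $\Lambda$. In the region where the rescaled cutoff differs from one, $F(S_d)$ is a symbol in $t$ at scale $\rho^2$. Integration by parts in $t$ therefore removes the cutoff, at a cost $O(\rho^{-1})$. We obtain
\[
\mathcal I=F(a)\Lambda^{-3-dp}\big(c_d(\alpha)+o(1)\big).
\]
Since $p\notin\mathcal E$, this contradicts \eqref{upper}.

\textbf{Case $d=1$.} Replace $V$ by a Taylor polynomial of very high degree. On a complex polydisc of radius $\lambda^{-C}$ it factors as $(x-\xi(t))V'$, where $\xi(0)=0$ and $V'(0,0)=a$. Each derivative of $\xi$ and $V'$ is bounded by a power of $\lambda$.

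The Taylor coefficients of $\Im\xi$ up to order $m_0$ cannot all be $O(\lambda^{-\infty})$. Otherwise, substituting $x=\xi(t)$ in \eqref{jet} would give $a_0=O(\lambda^{-\infty})$. Let $e$, of order $m\ge1$, be the first one that is not. Along a subsequence $|e|\ge\lambda^{-C}$, and
\[
\Im\xi(t)=e\,t^m(1+O(\lambda^C|t|))+O(\lambda^{-\infty}).
\]

We use the following expansion, for smooth $\psi$ with fixed compact support and $|s|\le1$:
\begin{equation}\label{exp}
\int F(y-is)\psi(y)\,dy=\sum_{j<p+2}s^jT_j(\psi)+\kappa_p|s|^ps\,\psi(0)+O(|s|^{p+2}\|\psi\|_{C^l}).
\end{equation}
Here the $T_j$ are fixed distributions, $l$ is fixed, and
\[
\kappa_p=-i\sqrt\pi\,\frac{\Gamma(-p/2)}{\Gamma((1-p)/2)}\ne0 .
\]
To prove it, expand $\psi$ by Taylor's formula. The remainder gives a function of $s$ with as many derivatives as we need. By scaling, each monomial $y^j$, with a cutoff, gives a power series in $s$ plus a multiple of $|s|^ps^{1+j}$. For $j=0$ this multiple is the finite part of $\int F(y-i)\,dy$, which is $\kappa_p$.

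Apply \eqref{exp} to the inner integral in $\mathcal I$, with $y=(x-\Re\xi)/\ell$ and $s=\Im\xi/\ell$. The terms $s^jT_j(\psi)$ are smooth in $t$ at scale $\ell^2$. So they contribute arbitrarily large negative powers of $\rho$, and hence of $\Lambda$. The last term has relative size $O(\lambda^C\rho^C\ell)$. Thus
\[
\mathcal I=\kappa_pF(a)|e|^pe\Big(\int\chi(t,0)|t|^{mp}t^me^{i\Lambda^2t}dt+o(\Lambda^{-2-2m(p+1)})\Big).
\]
The modulus of the last integral is asymptotic to
\[
2\,\Gamma(m(p+1)+1)\,|\sin(\pi mp/2)|\,\Lambda^{-2-2m(p+1)} .
\]
The sine is not zero, since $p$ is irrational. This again contradicts \eqref{upper}, and the theorem is proved.
\end{proof}

\section{Proof of asymptotic stability}

\begin{proof}[Proof of Theorem \ref{main}]
Let $v=ru$. By the estimates preceding \eqref{duh}, $e^{-it\partial_r^2}v(t)$ converges weakly in $H^1$ to some $v_+=ru_+$. The function $f(t)=v(t)-e^{it\partial_r^2}v_+$ satisfies
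\begin{equation}\label{two}
f(t)=-i\int_0^\infty e^{-is\partial_r^2}G(t+s)\,ds=e^{it\partial_r^2}(v(0)-v_+)+i\int_0^te^{is\partial_r^2}G(t-s)\,ds .
\end{equation}
Let $t_n\to\infty$. Along a subsequence, $v(t_n+\cdot)$ converges locally uniformly, and weakly in $H^1$ at each time, to a solution $w$ on $\R$. Passing to the limit in \eqref{two} shows that $w$ satisfies \eqref{duh}. By weak lower semicontinuity, $w$ satisfies the other hypotheses of Theorem \ref{liouville}. Hence
\[
w=e^{i(\omega t+\theta_0)}rQ_\omega .
\]
It remains to prove strong convergence and to identify $\omega$.

\textbf{Step 1. Away from the origin.} Apply Lemma \ref{inout} with the upper sign to the first formula in \eqref{two}, and with the lower sign to the second. For $y\ge L/4$ we have $\||G_r|+|G|/r\|_{L^2(r\ge y)}\lesssim y^{-\beta}$, with a constant that is uniform for $L\ge1$. Moreover $\partial_r\Pi_\kappa^-e^{it\partial_r^2}(v(0)-v_+)\to0$ in $L^2(r\ge0)$, since this wave moves to the left. Therefore
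\[
\limsup_{t\to\infty}\|\partial_r(\Pi_\kappa^++\Pi_\kappa^-)f(t)\|_{L^2(r\ge L)}
\]
tends to zero as $\kappa\to\infty$ for fixed $L$, and as $L\to\infty$ for fixed $\kappa$. The remaining frequencies contribute $O(\kappa)$ to $\|f_r\|_{L^2}$. By the Kolmogorov--Riesz theorem,
\[
f_r(t_n+s)\to w_r(s)\quad\text{in }L^2(r\ge L),\qquad\text{for all }L>0,\ s\in\R .
\]

\textbf{Step 2. Near the origin.} Integrate \eqref{virial} over $[t_n,t_n+1]$, with $a$ compactly supported and equal to $r$ near $0$. Recall that $e^{it\partial_r^2}v_+\to0$ in $H^1_{\rm loc}$. By weak convergence and compact embeddings, every term other than $\iint a'|v_r|^2$ converges to the corresponding term for $w$. So this term converges as well. Together with Step 1, this gives
\[
\int_0^1\|f_r(t_n+s)-w_r(s)\|_{L^2}^2\,ds\to0 .
\]

\textbf{Step 3. Conclusion.} The potential energy of $v(t_n+s)$ converges to that of $w(s)$. Also $\|f_r(t)\|_{L^2}^2=\|v_r(t)\|_{L^2}^2-\|\partial_rv_+\|_{L^2}^2+o(1)$ as $t\to\infty$. Conservation of energy then gives, for every $s$,
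\[
\lim_{n\to\infty}4\pi\int_0^\infty|f_r(t_n+s)-w_r(s)|^2dr=2E[u]-\|\nabla u_+\|_{L^2}^2-2E[Q_\omega].
\]
The right side does not depend on $s$, so it vanishes by Step 2. Hence $u(t_n)-e^{it_n\Delta}u_+\to e^{i\theta_0}Q_\omega$ in $\dot H^1$, and
\[
\omega^{1-s_c}E[Q]=E[u]-\tfrac12\|\nabla u_+\|_{L^2}^2 .
\]
Since $E[Q]\neq0$, this determines $\omega=\omega_+$ independently of the sequence $t_n$. This proves \eqref{res}.
\end{proof}

\end{document}
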